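\documentclass[a4paper,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\N{{\mathbb N}}
\def\Z{{\mathbb Z}}
\def\Sch{{\mathcal S}}
\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cC{{\mathcal C}}
\def\cJ{{\mathcal J}}
\def\eps{\varepsilon}
\def\le{\leqslant}
\def\ge{\geqslant}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{hyp}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Logarithmically slow dispersion]{Logarithmically slow dispersion in
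Schr\"odinger equations with periodic potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the optimal decay rate shared by all Schr\"odinger equations
with a smooth periodic potential and Schwartz data, for every period lattice
in dimension $d\ge4$ and for rational lattices in dimension three. Any given
rate which is faster than all negative powers of $\ln t$ fails for a generic
potential, even locally in space and on average in time. This is sharp, since
all negative powers of $\ln t$ are always attained. The main step is to
create, by a small smooth perturbation, a Bloch band which is flat up to
$2^{-r}$ on a ball of radius $r^{-A}$, at an energy below $r^A$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{General setting}
This paper concerns the large time behavior of solutions to
\begin{equation}\label{eq:S}
\left\{
\begin{aligned}
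 i\partial_t\psi+\Delta\psi&=V(x)\psi,\quad (t,x)\in\R\times\R^d,\\
 \psi_{\mid t=0}&=f\in\Sch(\R^d).
\end{aligned}
\right.
\end{equation}
The potential $V$ is real, smooth and periodic under a lattice $\Gamma$ of
full rank. We write $H_V=-\Delta+V$, $Y$ for a fundamental parallelepiped of
$\Gamma$, and
$\Gamma^*=\{p\in\R^d;\ p\cdot\Gamma\subset2\pi\Z\}$ for the dual lattice.
Our main result requires the following condition.

\begin{hyp}\label{hyp}
Either $d\ge4$ and $\Gamma$ is arbitrary, or $d=3$ and $\Gamma$ is rational:
all scalar products of elements of $\Gamma^*$ are integer multiples of one
number.
\end{hyp}

The three cubic lattices of $\R^3$ are rational.

Free solutions decay like $t^{-d/2}$ in $L^\infty$, and estimates of this
type underlie the small data theory of nonlinear equations. With a periodic
potential, the case $d=1$ is understood. Firsova \cite{Fi} obtained the rate
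$t^{-1/3}$ for finite gap potentials (see also \cite{Cai}), and Cuccagna
\cite{Cu} proved it for all smooth periodic potentials. Strichartz estimates
and nonlinear scattering were then derived in \cite{CV}. The same rate holds
for periodic Schr\"odinger operators on $\Z$ \cite{DFY}. These proofs use the
fact that the second and third derivatives of a one-dimensional band function
have no common zero.

For $d\ge2$, the spectrum of $H_V$ is absolutely continuous \cite{Th}, so
solutions tend to zero locally, and the motion is ballistic \cite{AK}.
Neither fact gives a rate of decay. Indeed, on periodic graphs which are not
locally finite, ballistic motion is compatible with the absence of dispersion
\cite{KPST}. Tao and Yang \cite{TY} proved that the edges of spectral gaps
are nondegenerate for generic bounded potentials, but time decay also depends
on what happens inside the spectrum, at all energies. That degenerate
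stationary points of a band slow waves down is familiar in optics \cite{FV}.

It is therefore natural to ask what replaces Cuccagna's theorem in higher
dimensions: which decay rates are valid for \emph{all} smooth periodic
potentials? Under Assumption~\ref{hyp}, we show that only logarithmic rates
are.

\subsection{Bloch decomposition}
Recall (see \cite{Ku}) that $H_V$ is the direct integral, over
$k\in\R^d/\Gamma^*$, of the operators $H_V(k)=(-i\nabla+k)^2+V$ on
$L^2(\R^d/\Gamma)$. They have compact resolvent, and $O(\lambda^d)$
eigenvalues below $\lambda^2$. If $V=\sum_q\widehat V(q)e^{iq\cdot x}$, we may
view $H_V(k)$ as acting on $\ell^2(k+\Gamma^*)$ by
\[
 (H_V(k)\varphi)(\xi)=|\xi|^2\varphi(\xi)
 +\sum_{q\in\Gamma^*}\widehat V(q)\varphi(\xi-q).
\]
The standard basis of this space is denoted by $(\delta_\xi)$, and scalar
products are antilinear in the first argument. The Fr\'echet space
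$\mathcal X=C^\infty(\R^d/\Gamma;\R)$ carries the norms
$\|V\|_s=\sum_q(1+|q|)^s|\widehat V(q)|$, $s\in\N$. A set is \emph{residual}
if it contains a countable intersection of dense open sets.

\subsection{Main result}

\begin{theorem}\label{th:main}
Let Assumption~\ref{hyp} hold, and let $\rho$ be a positive function with
\begin{equation}\label{eq:rho}
 \rho(T)(\ln T)^n\longrightarrow0\quad\text{as }T\to\infty,
 \quad\text{for all }n\in\N.
\end{equation}
Then for every $V$ in a residual subset of $\mathcal X$, there is a residual
set of $f\in\Sch(\R^d)$ for which the solution of \eqref{eq:S} satisfies
\[
 \limsup_{T\to\infty}\frac1{T\rho(T)}\int_0^T\|\psi(t)\|_{L^1(Y)}\,dt=\infty.
\]
\end{theorem}

Condition \eqref{eq:rho} cannot be relaxed to include any negative power of
$\ln T$, as the following complement shows.

\begin{proposition}\label{prop:upper}
For any $d$ and $\Gamma$, any $V\in\mathcal X$, $f\in\Sch(\R^d)$ and
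$n\in\N$,
\[
 \|\psi(t)\|_{L^\infty(\R^d)}=O\big((\ln t)^{-n}\big)
 \quad\text{as }t\to\infty.
\]
\end{proposition}

\begin{remark}
If $\rho$ is bounded, measurable and satisfies \eqref{eq:rho}, then its mean
over $[0,T]$ satisfies \eqref{eq:rho} too. Hence the pointwise bound
$\|\psi(t)\|_{L^\infty}=O(\rho(t))$ also fails generically. Taking
$\rho(T)=e^{-\sqrt{\ln T}}$ for $T\ge1$, we get solutions which belong to no
space $L^q(\R_+;L^p(\R^d))$ with $q<\infty$. So no global Strichartz estimate
holds for these potentials, whatever weights and loss of derivatives are
allowed. The situation recalls the logarithmic decay of waves outside a
trapping obstacle \cite{Bu}, although the metric here is Euclidean and $V$
may be arbitrarily small.
\end{remark}

Theorem~\ref{th:main} rests on a statement about Bloch bands.

\begin{theorem}\label{th:flat}
Let Assumption~\ref{hyp} hold, let $V_0$ be a real $\Gamma$-periodic
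trigonometric polynomial, and let $s\in\N$. There is $A>0$ such that, for
every large integer $r$, one can find a real trigonometric polynomial $V$,
$k\in\R^d$ and $0<E\le r^A$ with $\|V-V_0\|_s\le1/r$ and
\[
 \dist\big(E,\spec H_V(k+\kappa)\big)\le2^{-r},
 \qquad\forall\kappa\in\R^d,\ |\kappa|\le r^{-A}.
\]
\end{theorem}

We add three perturbations to $V_0$, of rapidly decreasing sizes. The first
has low frequencies, and gives the same energy to polynomially many
approximate Bloch waves. Many other eigenvalues may lie close to this energy,
and we have no description of them. The second perturbation couples the
chosen waves along star-shaped graphs. It moves one combination per star
faster than all the other eigenvalues, which allows us to isolate these
combinations. The third perturbation prescribes their effective Hamiltonian.

Several ingredients are classical. The perturbation of high energy plane
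waves goes back to work on the Bethe--Sommerfeld conjecture, see
\cite{Kar,Pa}. Prescribing the restriction of an operator to a cluster of
eigenvalues is in the spirit of \cite{CdV}. Our matrix model uses the flat
band created by an imbalance between two sublattices \cite{Su}. Lattice
points are found by the variance method of Kendall \cite{Ke} and the
convexity bound of Jarn\'ik \cite{Ja}. Proposition~\ref{prop:upper} relies on
the complex quasi-momenta of Thomas \cite{Th}.

\begin{remark}
We do not determine the optimal rate for $d=2$, or for irrational lattices
when $d=3$. Assumption~\ref{hyp} enters only in Section~\ref{sec:points},
where we need many lattice points very close to one sphere.
\end{remark}

Section~\ref{sec:model} treats the matrix model. The momenta are selected in
Section~\ref{sec:points}, and Theorem~\ref{th:flat} is proved in
Section~\ref{sec:constr}. The two statements on time decay are established in
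Section~\ref{sec:time}.

In Sections~\ref{sec:model}--\ref{sec:constr}, $r$ is large and the constants
$C,c>0$ do not depend on $r$. \emph{The exponent in $r^{O(1)}$ or $r^{-O(1)}$
depends on $d$ only.} Shifting the energy, we assume $\widehat V_0(0)=0$.

\section{A finite dimensional model}\label{sec:model}

Set
\[
 \cA=\{\alpha\in\N^d;\ |\alpha|\le r\},\qquad
 \cC=\cA\times\{0,\dots,d\},\qquad N=\#\cC.
\]
A family $(v_c)_{c\in\cC}$ in $\R^d$, with $|v_c|\le2$, is called
\emph{$\vartheta$-balanced} if, for each $\alpha$, the convex hull of
$v_{\alpha,0},\dots,v_{\alpha,d}$ contains $0$, and any $d$ of these vectors
have a determinant of modulus at least $\vartheta$. We put
\[
 \Omega(\zeta)=\sum_{\ell=1}^d\zeta_\ell\Omega_\ell
 =\operatorname{diag}(v_c\cdot\zeta)_{c\in\cC},\qquad
 \mathbb D=\{\zeta\in\C^d;\ \max_\ell|\zeta_\ell|\le1\}.
\]

\begin{lemma}\label{lem:model}
Let $(v_c)$ be $\vartheta$-balanced, with $\vartheta\ge r^{-O(1)}$. There is
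$n_0=n_0(d)$ with the following property. Let $G(\zeta,h)$ be an $N\times N$
matrix, depending continuously on $\zeta\in\mathbb D$ and on a Hermitian
matrix $h$ with $\|h\|\le r^{n_0}$. Suppose that $G$ is holomorphic in
$\zeta$, Hermitian for real $\zeta$, and
\[
 \|G(\zeta,h)-h-\Omega(\zeta)\|\le r^{-n_0}.
\]
Then there is $h$ such that, for all real $\zeta\in\frac14\mathbb D$, the
matrix $G(\zeta,h)$ has an eigenvalue of modulus at most $2^{-r}$.
\end{lemma}

\begin{proof}
Fix $\alpha$, and write $\sum_ip_iv_{\alpha,i}=0$ with $p_i\ge0$ and
$\sum p_i=1$. Cramer's rule gives $p_i\ge c\vartheta$. In the block
$\C^{d+1}$ with label $\alpha$, let $u_\alpha=(\sqrt{p_i})_i$. The vectors
$\Omega_\ell u_\alpha$ are orthogonal to $u_\alpha$, and together with
$u_\alpha$ they have a determinant of modulus at least
$\vartheta\prod_i\sqrt{p_i}$. Define $f_{\alpha,\ell}\perp u_\alpha$ in this
block by
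$\langle f_{\alpha,\ell},\Omega_mu_\alpha\rangle=\delta_{\ell m}$. The matrix
$S$ with columns $u_\alpha$, $f_{\alpha,\ell}$ satisfies
$\|S^{\pm1}\|\le r^{O(1)}$.

We work with $S^*GS$, in the coordinates $(x_\alpha,y_{\alpha,\ell})$. The
$(x,x)$ block of $S^*\Omega(\zeta)S$ vanishes, and its $(y,x)$ block sends $x$
to $(\zeta_\ell x_\alpha)_{\alpha,\ell}$. For $\alpha\ne0$, choose
$\ell(\alpha)$ with $\alpha_{\ell(\alpha)}>0$, and let $\alpha^-$ be obtained
by lowering this entry by one. Write
$y_\alpha=y_{\alpha^-,\ell(\alpha)}$. These coordinates are distinct, and we
collect the remaining $y_{\alpha,\ell}$ in a vector $z$. For
$\theta\in\R^\cA$ and a large number $\Theta$, define $h_\theta$ by requiring
that $S^*h_\theta S$ represent the form
\[
 -2\RE\sum_{\alpha\neq0}\overline{y_\alpha}x_\alpha+\Theta|z|^2
 +\sum_{\alpha\in\cA}\theta_\alpha\RE(\overline{x_0}x_\alpha).
\]
Eliminating $z$ by a Schur complement turns $S^*G(\zeta,h_\theta)S$ into
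$P(\zeta)+R$, where
\[
 P(\zeta)=\begin{pmatrix}0&B(\zeta)^T\\ B(\zeta)&D(\zeta)\end{pmatrix},
 \qquad (B(\zeta)x)_\alpha=\zeta_{\ell(\alpha)}x_{\alpha^-}-x_\alpha,
\]
and $\|D(\zeta)\|\le r^{O(1)}$. The matrix $R$ is the $\theta$-term, plus an
error of norm at most $r^{O(1)}(\Theta^{-1}+r^{-n_0})$.

After deletion of the column $x_0$, the matrix $B(\zeta)$ is square and
triangular, and the nonzero entries of its inverse are monomials in $\zeta$,
up to sign. So $P(\zeta)$, with the row and column $x_0$ deleted, has an
inverse of norm at most $r^{O(1)}$ on all of $\mathbb D$. Moreover, the vector
$X(\zeta)=((\zeta^\alpha)_\alpha,0)$ satisfies $PX=0$ and $X^TP=0$. The Schur
complement $e(\zeta,\theta)$ of $P+R$ onto $x_0$ is therefore
$X^TRX+O(r^{O(1)}\|R\|^2)$. Thus there is $n_1=n_1(d)$ such that, on
$\mathbb D$,
\begin{equation}\label{eq:e}
 \Big|e(\zeta,\theta)-\sum_{\alpha\in\cA}\theta_\alpha\zeta^\alpha\Big|
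 \le r^{n_1}\big(|\theta|_\infty^2+\Theta^{-1}+r^{-n_0}\big),
\end{equation}
provided $|\theta|_\infty$, $\Theta^{-1}$ and $r^{-n_0}$ are at most
$r^{-n_1}$. We may assume $n_1\ge d$.

Take $\theta_*=r^{-n_1-1}$ and $\Theta=r^{2n_1+2}$. Choose $n_0\ge2n_1+2$ so
large that $\|h_\theta\|\le r^{n_0}$ on the cube
$|\theta|_\infty\le\theta_*$. On this cube, the right side of \eqref{eq:e} is
at most $\theta_*$. The Taylor coefficients $e_\alpha(\theta)$ of $e$ at
$\zeta=0$ are real. By Cauchy's estimates, the continuous map
$\theta\mapsto(\theta_\alpha-e_\alpha(\theta))_{\alpha\in\cA}$ sends the cube
into itself. At a fixed point, given by Brouwer's theorem, $e_\alpha=0$ for
all $|\alpha|\le r$. Since $|e|\le1$ on $\mathbb D$, Schwarz's lemma yields
$|e|\le4^{-r}$ on $\frac14\mathbb D$. There, $G$ has a singular value at most
$\|S^{-1}\|^24^{-r}\le2^{-r}$.
\end{proof}

\section{Selection of the momenta}\label{sec:points}

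Attach $L=N^3$ \emph{leaves} to each $c\in\cC$, and call $c$ the
\emph{center} of the resulting star. Let $\cJ$ be the set of all centers and
leaves, and $M=\#\cJ\le r^{O(1)}$.

\subsection{Directions in general position}

\begin{lemma}\label{lem:dir}
There are unit vectors $(\omega_j)_{j\in\cJ}$ and $\vartheta\ge r^{-O(1)}$
such that:
\begin{itemize}
\item[(a)] $|\omega_j\cdot p|\ge\vartheta$ for $p\in\supp\widehat V_0$, and
$|\omega_j\pm\omega_l|\ge\vartheta$ for $j\ne l$.
\item[(b)] $|(\omega_i-\omega_l)\cdot(\omega_j-\omega_l)|\ge\vartheta$
whenever $i\ne l$ and $j\ne l$.
\item[(c)] For distinct leaves $j_1,\dots,j_d$ of $c$, we have
$|\det(\omega_{j_m}-\omega_c)_{1\le m\le d}|\ge\vartheta$.
\item[(d)] The vectors
$v_c=\omega_c+L^{-1}\sum_{j\text{ leaf of }c}\omega_j$ are
$\vartheta$-balanced.
\end{itemize}
If $d=3$, there is in addition $0<\nu\le r^{O(1)}$ with
$\nu\omega_j\in\Gamma^*$ for all $j$.
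\end{lemma}

\begin{proof}
We choose the points one at a time, each center after its leaves. The new
point has to avoid the following $O(M^d)$ affine hyperplanes:
\begin{itemize}
\item the hyperplanes $p^\perp$, for $p\in\supp\widehat V_0$;
\item one hyperplane through each set of at most $d$ points taken among the
earlier points and their opposites;
\item the zero sets of $(\pm\omega_i-\omega_l)\cdot(\pm\omega_j-\omega_l)$,
for distinct $i,j,l$ of which two have been treated;
\item for a center $c=(\alpha,i)$ and each set of at most $d-1$ earlier
vectors $v_{\alpha,i'}$, a hyperplane containing all positions of $\omega_c$
for which $v_c$ lies in their span.
\end{itemize}
On the unit sphere, the expression in the third item is affine in each of its
three points. Its gradient is, up to sign, the sum or the difference of the
other two.

If $d\ge4$, a comparison of areas lets us stay at distance at least $cM^{-d}$
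from all these hyperplanes. This gives (a)--(c), and the determinant bounds
in (d), with $\vartheta=(cM^{-d})^d$.

If $d=3$, put $R=M^{10}$. The squared norm takes $O(R^2)$ values on the
points of $\Gamma^*$ of norm at most $R$. So some sphere of radius
$0<\nu\le R$ contains at least $cR$ of them. A plane contains $O(R^{2/3})$ of
these points. Indeed, among $n\ge3$ points on a circle of radius at most $R$,
three consecutive ones span an area $O(R^2n^{-3})$, and the area of a
nondegenerate lattice triangle is bounded below. As $M^3R^{2/3}=o(R)$, we can
choose each $\nu\omega_j$ among these lattice points, with $\omega_j$ off all
the planes. The scalar products, squared distances and determinants in
(a)--(d) are then nonzero. They become integers after multiplication by
constants and by bounded powers of $\nu$ and $L$, so their moduli are at
least $r^{-O(1)}$.

In both cases, the linear relation between
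$v_{\alpha,0},\dots,v_{\alpha,d}$ has nonzero coefficients. We make them
positive by replacing some whole stars by their opposites. This preserves all
the other conditions.
\end{proof}

\subsection{Lattice points close to a sphere}
We now fix two exponents: first $b$, large in terms of $d$ and $s$, and then
$a$, large in terms of $b$.

\begin{lemma}\label{lem:points}
The directions in Lemma~\ref{lem:dir} can be chosen so that there exist
$r\le Q\le r^{O(1)}$, $\lambda\in[r^a,2r^a]$, $k\in\R^d$, and points
$\xi_j\in k+\Gamma^*$, $q_j\in\Gamma^*$ with $0<|q_j|\le Q$, having the
following properties. Put $D_j(p)=|\xi_j+p|^2-|\xi_j|^2$.
\begin{itemize}
\item[(i)] $|\xi_j/\lambda-\omega_j|\le r^{-b}$ and
$\big||\xi_j|^2-\lambda^2\big|\le r^{-b-1}$.
\item[(ii)] $|D_j(p)|\ge c$ for $p\in\Gamma^*$ with $0<|p|\le rQ$. The numbers
$\sigma_j=D_j(q_j)^{-1}+D_j(-q_j)^{-1}$ have a common sign $\sigma=\pm1$, and
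$|\sigma_j|\ge r^{-O(1)}$.
\item[(iii)] $|\xi_j\cdot q_j|\le r^{O(1)}$, whereas
$|\xi_j\cdot p|\ge\lambda^{3/4}$ if $p\in\supp\widehat V_0$ or $p=q_l$,
$l\ne j$.
\item[(iv)] If $d\ge4$, then $\dist(2k,\Gamma^*)\ge c$. If $d=3$, then
$|k|=\lambda^{-5/4}$, $\xi_j=k+\lambda\omega_j$, and
$|\lambda k\cdot\omega_j|\ge\lambda^{-1/2}$.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{The case $d=3$.} By rationality, $\Gamma^*\cap\omega_j^\perp$ contains
two independent vectors $q',q''$ of length at most $r^{O(1)}$. Each
$\omega_l$, $l\neq j$, is orthogonal to at most one vector $q'+nq''$. So we
can take $q_j$ of this form, with $0\le n\le M$, orthogonal to none of them.
Let $Q\ge r$ bound all $|q_j|$, let $\lambda$ be a multiple of $\nu$, and take
$k$ of length $\lambda^{-5/4}$ with $|k\cdot\omega_j|\ge c|k|/M$ for all $j$.
For $p\in\Gamma^*$ with $|p|\le rQ$, there are two possibilities. Either
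$|\omega_j\cdot p|\ge c/\nu$, and then $|\xi_j\cdot p|\ge\lambda^{3/4}$. Or
$\omega_j\cdot p=0$, and then $D_j(p)=|p|^2+o(1)$. All the claims follow,
with $\sigma=1$.

\emph{The case $d\ge4$.} By (a), there is a unit vector $e_j\perp\omega_j$
with $|e_j\cdot\omega_l|\ge r^{-O(1)}$ for $l\ne j$. Let $Q$ be a sufficiently
large power of $r$, and take $q_j\in\Gamma^*$ within $O(1)$ of $Qe_j/2$. Move
$\omega_j$ by $O(1/Q)$ into the unit sphere of $q_j^\perp$. Any
$p\in\Gamma^*\setminus\R q_j$ is at distance at least $c/Q$ from $\R q_j$.
Comparing areas again, we can therefore arrange that
\[
 |\omega_j\cdot p|\ge r^{-O(1)},\qquad
 p\in\Gamma^*\setminus\R q_j,\quad |p|\le rQ.
\]
Lemma~\ref{lem:dir} remains true with $\vartheta/2$, and
$|\omega_j\cdot q_l|\ge r^{-O(1)}$ for $l\ne j$.

Fix $j$, and write $\xi=\varrho\,\omega+zq_j/|q_j|$, where $\varrho\ge0$ and
$\omega$ is a unit vector of $q_j^\perp$. With $Z=r^2QM$, define
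\[
 g(\xi)=\beta\big(r^b|\omega-\omega_j|\big)\,
 \beta\Big(\frac zZ-\frac32\Big)\,
 \beta\big(r^{b+1}(|\xi|^2-\lambda^2)\big),
\]
where $0\le\beta\in C_0^\infty(-\frac12,\frac12)$ equals $1$ near $0$. Every
$\xi_j\in\supp g$ satisfies (i)--(iii). Indeed, for $p=tq_j/|q_j|$ we have
$D_j(p)=2zt+t^2$, so that $\sigma_j=-2/(4z^2-|q_j|^2)$. For the other $p$ in
question, $|\xi_j\cdot p|\ge\lambda^{3/4}$.

It remains to choose $k$. The Fourier coefficients of the function
$k\mapsto\sum_{p\in\Gamma^*}g(k+p)$ are proportional to $\widehat g(\gamma)$,
$\gamma\in\Gamma$. By Parseval's identity, the proportion of those
$k\in\R^d/\Gamma^*$ at which it vanishes is at most
\begin{equation}\label{eq:var}
 \sum_{\gamma\in\Gamma\setminus\{0\}}
 |\widehat g(\gamma)/\widehat g(0)|^2.
\end{equation}
Split $\gamma=\gamma_\perp+\gamma_\parallel$ with respect to $q_j$. In the
next two estimates, the exponent $C$ may depend on $b$, but not on $a$. A
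derivative of $g$ costs a factor $r^C$ along $q_j$, and $\lambda r^C$ in the
other directions. Repeated integration by parts shows that the terms with
$|\gamma_\parallel|>\lambda^{1/10}$ or $|\gamma_\perp|>\lambda^{11/10}$
contribute $O(\lambda^{-1})$ to \eqref{eq:var}.

For the other terms, we use the variables $(\omega,z,u)$ with $u=|\xi|^2$, in
which $d\xi=\frac12\varrho^{d-3}d\omega\,dz\,du$. Stationary phase on the
sphere $\mathbb S^{d-2}$ gives
\[
 |\widehat g(\gamma)/\widehat g(0)|^2\le r^C(\lambda|\gamma_\perp|)^{2-d}.
\]
Since $d\ge4$, those with $|\gamma_\perp|\ge\lambda^{-1/4}$ contribute at most
\[
 r^C\lambda^{2-d}\lambda^{1/10}
 \big(\lambda^{(d-2)/4}+\lambda^{11/10}\big)\le\lambda^{-1/2}.
\]
If $|\gamma_\perp|<\lambda^{-1/4}$, we integrate by parts once in $z$, with
$\omega$ and $u$ fixed. As $\partial_z\varrho=O(Z/\lambda)$, we get
$|\widehat g(\gamma)/\widehat g(0)|\le C/(Z|\gamma|)$. These $\gamma$ lie in a
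tube of radius one, so they contribute $O(Z^{-2})$.

Thus \eqref{eq:var} is $o(1/M)$. Outside a set of $k$ of measure $o(1)$, all
$M$ supports meet $k+\Gamma^*$, and we can also impose (iv).
\end{proof}

\section{Construction of the potential}\label{sec:constr}

We use the notation
\[
 \eps=r^{-b/3},\qquad E_1=\lambda^2-\sigma r^{-b},\qquad
 e_{il}(x)=e^{\sqrt{-1}\,(\xi_i-\xi_l)\cdot x}\quad(i\ne l).
\]
The function $e_{il}$ is $\Gamma$-periodic. It acts on $\ell^2(k+\Gamma^*)$ as
the shift by $\xi_i-\xi_l$.

\subsection{Quasimodes and correctors}

\begin{lemma}\label{lem:tune}
There is $w\in[0,\eps]^\cJ$ such that the potential
$V_1=V_0+2\sum_jw_j\cos(q_j\cdot x)$ and the operator $H_1=H_{V_1}(k)$ have
the following properties. There are orthonormal, finitely supported vectors
$\psi_j$ with
\begin{equation}\label{eq:qm}
 \psi_j=\delta_{\xi_j}+O(\eps),\qquad (H_1-E_1)\psi_j=O(e^{-r}).
\end{equation}
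For $i\ne l$ and any $j$, there is a finitely supported $y=O(1)$ such that
\begin{equation}\label{eq:corr}
 e_{il}\psi_j=\delta_{jl}\,m_{il}\psi_i+(H_1-E_1)y+O(e^{-r}),
\end{equation}
where $m_{il}=\langle\psi_i,e_{il}\psi_l\rangle=1+O(\eps)$.
\end{lemma}

\begin{proof}
Let $\cB=\{p\in\Gamma^*;\ |p|\le rQ\}$. For a function $g$ on $\xi+\cB$,
identified with a function on $\cB$, set
$\|g\|_*=\|e^{|p|/Q}g\|_{\ell^2(\cB)}$. All frequencies of $V_1$ have length
at most $Q$. Hence the weight changes the matrix entries of $V_1$ by bounded
factors. Also, $H_1g$ differs from its restriction to $\xi+\cB$ by
$O(e^{-r}\|g\|_*)$.

The compression of $H_1-E_1$ to $\xi_j+\cB$ is $T_j=D_j+V_1-z_j$, where
\[
 z_j=E_1-|\xi_j|^2=-\sigma r^{-b}(1+o(1)).
\]
Let $T_j'$ be its compression to $\cB\setminus\{0\}$. If $q\ne\pm q_j$ is a
frequency of $V_1$, then (iii) gives $|D_j(p+q)-D_j(p)|\ge\lambda^{3/4}$ on
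$\cB$. Together with (ii), this shows that on $\cB\setminus\{0\}$, with or
without the weight,
\[
 \big\||D_j|^{-1/2}(V_1-z_j)|D_j|^{-1/2}\big\|\le C\eps,\qquad
 \big\||D_j|^{-1/2}V_1\delta_0\big\|\le C(w_j+\lambda^{-3/8}).
\]
Therefore
\begin{equation}\label{eq:inv}
 (T_j')^{-1}=|D_j|^{-1/2}\big(\sgn D_j+O(\eps)\big)|D_j|^{-1/2}.
\end{equation}
The vector $\phi_j=\delta_0-(T_j')^{-1}V_1\delta_0$ satisfies
$\|\phi_j-\delta_0\|_*\le C\eps$ and $T_j\phi_j=-\Phi_j(w)\delta_0$, with
\[
 \Phi_j(w)=z_j+\langle V_1\delta_0,(T_j')^{-1}V_1\delta_0\rangle
 =z_j+\sigma_jw_j^2+O(\eps w_j^2+\lambda^{-3/4}).
\]
The function $\sigma\Phi_j$ is continuous. It is negative on the face
$w_j=0$. It is positive on the face $w_j=\eps$, because
$\eps=o(|\sigma_j|)$ and $z_j=O(\eps^3)$. By the Poincar\'e--Miranda theorem,
the $\Phi_j$ have a common zero $w$. Normalizing the $\phi_j$, we obtain
vectors $\psi_j$ with disjoint supports which satisfy \eqref{eq:qm}.

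We turn to \eqref{eq:corr}. If $j\ne l$, then $e_{il}\psi_j$ is supported in
$\xi'+\cB$, with $\xi'=\xi_j+\xi_i-\xi_l$. By (b) and (i),
\begin{equation}\label{eq:off}
 \big||\xi'|^2-E_1\big|=2|(\xi_j-\xi_l)\cdot(\xi_i-\xi_l)|+O(1)
 \ge\lambda^2r^{-O(1)}.
\end{equation}
So the diagonal of $H_1-E_1$ has modulus at least $\lambda$ on this box. The
compression to the box is invertible for $\|\cdot\|_*$, and this provides $y$.

If $j=l$, consider any $g$ on $\xi_i+\cB$ with $\|g\|_*\le2$. Let $y$ be
$(T_i')^{-1}$ applied to the restriction of $g$ to $\cB\setminus\{0\}$. By
\eqref{eq:inv}, $\|y\|_*\le C$ and
$g-T_iy=(g(0)+O(\eps))\delta_0$. Apply this to $g=e_{il}\psi_l$ and to
$g=\psi_i$, and eliminate $\delta_0$. We obtain \eqref{eq:corr} with some
coefficient $1+O(\eps)$ in front of $\psi_i$. Pairing with $\psi_i$ and using
\eqref{eq:qm}, we see that this coefficient is $m_{il}+O(e^{-r})$.
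\end{proof}

\subsection{Isolating a cluster of eigenvalues}
Define $U=\sum m_{il}^{-1}e_{il}$, where the sum runs over the edges of all
the stars, in both orientations. It is real, since
$m_{li}=\overline{m_{il}}$, and $\|U\|_0\le4M$. For $c\in\cC$, put
\[
 t_c=\frac1{\sqrt2}\Big(\psi_c+\frac1{\sqrt L}
 \sum_{j\text{ leaf of }c}\psi_j\Big),
\]
and define $t_c^0$ in the same way with $\delta_{\xi_j}$ in place of $\psi_j$.
The adjacency matrix of the union of the stars has eigenvalues $\pm\sqrt L$
and $0$, and the $t_c^0$ span its top eigenspace. Finally, set
\[
 \tau_0=\lambda^{-s-2d-10},\qquad \mu=\tau_0\lambda^{-d-1},\qquad
 K_\tau=H_1-E_1+\tau(U-\sqrt L).
\]

\begin{lemma}\label{lem:slow}
If $\varphi$ is a unit vector orthogonal to all the $t_c$, and
$\|(H_1-E_1)\varphi\|\le\lambda^{-1}$, then
$\langle\varphi,U\varphi\rangle\le\sqrt L-1$.
\end{lemma}

\begin{proof}
We have $\|(|\xi|^2-E_1)\varphi\|\le C$. So $\varphi$ has norm
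$O(\lambda^{-1/2})$ outside the shell
$\Sigma=\{\xi;\ ||\xi|^2-E_1|\le\lambda^{1/2}\}$.

When $d=3$, we also discard the points $2k-\xi_c$, $c\in\cC$. To justify
this, let $\psi_c^-(2k-\xi)=\overline{\psi_c(\xi)}$. Since $V_1$ is real,
\eqref{eq:qm} and (iv) give
\[
 (H_1-E_1+4\lambda k\cdot\omega_c)\psi_c^-=O(\lambda^{-1}).
\]
Hence $\langle\psi_c^-,\varphi\rangle=O(\lambda^{-1/2})$, and
$\varphi(2k-\xi_c)=O(\eps)$.

In all dimensions, we may thus write
$\varphi=\varphi_0+\varphi_1+O(r^{O(1)}\eps)$. Here $\varphi_0$ is the
restriction of $\varphi$ to the points $\xi_j$. The vector $\varphi_1$ is its
restriction to a set $\Sigma'\subset\Sigma$ which contains no $\xi_j$, and
whose distance to the points $\pm\xi_c$ is bounded below by a constant.

By \eqref{eq:off}, $\langle\varphi_1,U\varphi_0\rangle=0$, and the compression
of $U$ to the points $\xi_j$ is the adjacency matrix up to $O(M\eps)$. As
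$\langle t_c^0,\varphi_0\rangle=O(r^{O(1)}\eps)$, we get
$\langle\varphi_0,U\varphi_0\rangle\le r^{O(1)}\eps$.

For a leaf $j$ of $c$ and $p=\xi_j-\xi_c$, we have
\[
 |\xi\pm p|^2-|\xi|^2=\pm2(\xi\mp\xi_c)\cdot p+|\xi_j|^2-|\xi_c|^2.
\]
Fix $\xi\in\Sigma'$, $c$, and the sign. If $\xi\pm p$ belonged to $\Sigma$ for
$d$ different leaves, then (c) would force
$|\xi\mp\xi_c|\le r^{O(1)}\lambda^{-1/2}$, which is excluded. So the
compression of $U$ to $\Sigma'$ has at most $2dN$ nonzero entries per row,
each of modulus at most $2$. Altogether,
$\langle\varphi,U\varphi\rangle\le4dN+1\le N^{3/2}-1$.
\end{proof}

\begin{proposition}\label{prop:isol}
For some $\tau\in[\tau_0,2\tau_0]$, the operator $K_\tau$ has exactly $N$
eigenvalues in $(-\mu,\mu)$, all of modulus at most $\tau_0^2\lambda$. Their
spectral subspace has an orthonormal basis of the form
$t_c^0+O(r^{O(1)}\eps)$, $c\in\cC$.
\end{proposition}

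\begin{proof}
Let $K_\tau'$ be the compression of $K_\tau$ to the orthogonal complement of
the $t_c$. It has compact resolvent and is affine in $\tau$, so its
eigenvalues and normalized eigenvectors can be arranged in analytic branches
$z(\tau)$, $\varphi(\tau)$ \cite[Chapter VII]{Kato}. Suppose that
$\tau\in[\tau_0,2\tau_0]$ and $|z(\tau)|\le\mu$. Since
$\|K_\tau t_c\|\le r^{O(1)}\tau_0$, we have
$\|(H_1-E_1)\varphi\|\le r^{O(1)}\tau_0$. Lemma~\ref{lem:slow} then gives
\[
 z'(\tau)=\langle\varphi,(U-\sqrt L)\varphi\rangle\le-1.
\]
So each branch lies in $[-\mu,\mu]$ only on an interval of length at most
$2\mu$. There are $O(\lambda^d)$ branches which reach $[-\mu,\mu]$, and
$\lambda^d\mu=o(\tau_0)$. We can therefore choose $\tau$ such that $K_\tau'$
has no spectrum in $[-\mu,\mu]$. By interlacing, $K_\tau$ has at most $N$
eigenvalues in $(-\mu,\mu)$.

On the other hand, \eqref{eq:corr} yields
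\[
 Ut_c=\sqrt L\,t_c+(H_1-E_1)y_c+O(r^{O(1)}e^{-r}),\qquad
 \|y_c\|\le r^{O(1)}.
\]
Consequently $\|K_\tau(t_c-\tau y_c)\|\le r^{O(1)}\tau_0^2$. The vectors
$t_c-\tau y_c$ are almost orthonormal, so $K_\tau$ has at least $N$
eigenvalues of modulus at most $\tau_0^2\lambda$. These vectors lie within
$\tau_0^2\lambda/\mu\le\lambda^{-1}$ of the spectral subspace. Projecting and
orthonormalizing them gives the required basis.
\end{proof}

\subsection{The effective Hamiltonian}

\begin{proof}[Proof of Theorem~\ref{th:flat}]
Choose one leaf $j(c)$ of each center. For a Hermitian matrix $h$ indexed by
$\cC$, define the real potential
\[
 W_h=2\sum_{c\ne c'}h_{cc'}e_{cc'}
 +\sqrt L\sum_ch_{cc}\big(e_{c\,j(c)}+e_{j(c)\,c}\big).
\]
By \eqref{eq:off} and (i),
\begin{equation}\label{eq:entries}
 \langle t_c^0,W_ht_{c'}^0\rangle=h_{cc'},\qquad
 \langle t_c^0,2\lambda^{-1}\xi\,t_{c'}^0\rangle
 =\delta_{cc'}\big(v_c+O(r^{-b})\big).
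\end{equation}
With $\tau$ from Proposition~\ref{prop:isol}, set
\[
 \eta=\tau_0^{3/2},\qquad V=V_1+\tau U+\eta W_h,\qquad E=E_1+\tau\sqrt L.
\]
Let $\|h\|\le r^{n_0}$ and $\zeta\in\mathbb D$. The choices of $b$ and
$\tau_0$ ensure $\|V-V_0\|_s\le1/r$. We have
\[
 H_V(k+\eta\zeta/\lambda)-E=K_\tau+\eta X,\qquad
 X=W_h+2\lambda^{-1}\zeta\cdot\xi+\eta\lambda^{-2}\zeta\cdot\zeta.
\]
Let $\Pi$ be the spectral projection of $K_\tau$ onto $(-\mu,\mu)$, and
$R=K_\tau^{-1}(1-\Pi)$. The inequality
$\|\xi\varphi\|^2\le\langle\varphi,K_\tau\varphi\rangle
+C\lambda^2\|\varphi\|^2$ shows that $X\Pi$ and $\Pi X$ have norm at most
$r^{O(1)}$, and that $\|XR\|\le r^{O(1)}/\mu$. Since
$\eta/\mu\le\lambda^{-4}$, the Schur complement of $K_\tau+\eta X$ onto the
range of $\Pi$ is well defined. It equals $\eta G(\zeta,h)$, where
\[
 G=\eta^{-1}\Pi K_\tau\Pi+\Pi X\Pi+O(r^{O(1)}\eta/\mu).
\]
The first term has norm at most $\tau_0^{1/2}\lambda$. In the basis of
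Proposition~\ref{prop:isol}, \eqref{eq:entries} gives
\[
 G(\zeta,h)=h+\Omega(\zeta)+O(r^{O(1)}\eps).
\]
For $b$ large, Lemma~\ref{lem:model} applies and provides $h$. For real
$\zeta\in\frac14\mathbb D$, take a unit vector $x$ with $\|Gx\|\le2^{-r}$. By
definition of the Schur complement, there is $\varphi$ with $\Pi\varphi=x$ and
$(K_\tau+\eta X)\varphi=\eta Gx$. Thus
\[
 \dist\big(E,\spec H_V(k+\kappa)\big)\le2^{-r}
 \quad\text{for }|\kappa|\le\eta/(4\lambda).
\]
Both $E$ and $\lambda/\eta$ are bounded by a fixed power of $r$.
\end{proof}

\section{Large time behavior}\label{sec:time}

\subsection{The lower bound}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Set
\[
 \mathcal M_T(V,f)=\frac1T\int_0^T\|e^{-itH_V}f\|_{L^1(Y)}\,dt.
\]
This is a seminorm in $f$, and it is continuous on $\mathcal X\times\Sch$ by
Duhamel's formula. So the sets
\[
 \mathcal O_n=\{(V,f);\ \mathcal M_T(V,f)>n\rho(T)\text{ for some }T>n\}
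\]
are open. By the Kuratowski--Ulam theorem, it suffices to prove that they are
dense. Fix a real trigonometric polynomial $V_0$, $s\in\N$, $f_0\in\Sch$, and
a continuous seminorm on $\Sch$. Apply Theorem~\ref{th:flat}, and put
$T=2^r$ and $I=[E-T^{-1},E+T^{-1}]$. The exponents $A_1,A_2$ below do not
depend on $r$.

For $|\kappa|\le r^{-A}$, the operator $H_V(k+\kappa)$ has a unit eigenvector
with eigenvalue in $I$. At least half of its mass lies in
$|\xi|^2\le2E+C$. Hence there is $\xi_*\in k+\Gamma^*$ with $|\xi_*|\le r^A$
and
\[
 \int_{|\kappa|\le r^{-A}}
 \big\|\mathbf 1_I(H_V(k+\kappa))\delta_{\xi_*+\kappa}\big\|^2d\kappa
 \ge r^{-A_1}.
\]
Fix $g_0\in\Sch$ such that $\widehat g_0$ equals $1$ near $0$ and is supported
in a ball which injects into $\R^d/\Gamma^*$. The wave packet
$g=e^{i\xi_*\cdot x}g_0$ then satisfies
$\|\mathbf 1_I(H_V)g\|^2\ge cr^{-A_1}$. If $m_g$ is its spectral measure,
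\[
 \frac1T\int_{-T}^T\Big(1-\frac{|t|}T\Big)e^{itE}
 \langle g,e^{-itH_V}g\rangle\,dt
 =\int\Big(\frac{\sin(T(x-E)/2)}{T(x-E)/2}\Big)^2dm_g(x)\ge cr^{-A_1}.
\]
Splitting the scalar product over the cells, we infer
\[
 \sum_{\gamma\in\Gamma}\|g_0\|_{L^\infty(Y+\gamma)}\,
 \mathcal M_T\big(V,g(\cdot+\gamma)\big)\ge cr^{-A_1}.
\]
The second factor is bounded and the first decays rapidly. So there is
$\gamma$ with $|\gamma|\le r$ such that $\widetilde g=g(\cdot+\gamma)$
satisfies $\mathcal M_T(V,\widetilde g)\ge cr^{-A_1}$.

The chosen seminorm of $\widetilde g$ is at most $r^{A_2}$. One of the two
functions $f=f_0\pm r^{-A_2-1}\widetilde g$ satisfies
\[
 \mathcal M_T(V,f)\ge cr^{-A_1-A_2-1}\ge c'(\ln T)^{-A_1-A_2-1}.
\]
By \eqref{eq:rho}, $(V,f)\in\mathcal O_n$ for large $r$. This pair is within
$1/r$ of $(V_0,f_0)$ for the chosen seminorms, which proves density.
\end{proof}

\subsection{Sharpness}
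Here $d$, $\Gamma$ and $V$ are arbitrary and fixed, $H=H_V$, and $k$ stays in
a bounded set. Fix $\gamma_0\in\Gamma\setminus\{0\}$ and
$\mathbf e=\gamma_0/|\gamma_0|$. We first bound the length of an almost affine
piece of a band.

\begin{lemma}\label{lem:thomas}
Let $\Lambda$ be large, $0<\delta\le1$, and let $u,v\in\R$ satisfy
$|u|+|v|\le\Lambda^2$. If
$\dist(u+vx,\spec H(k+x\mathbf e))\le\delta$ for all $x$ in an interval
$I\subset[-1,1]$, then $|I|\le C\delta^{\Lambda^{-d-1}}$.
\end{lemma}

\begin{proof}
Let $K(x)=H(k+x\mathbf e)-u-vx$, for $x\in\C$. Apart from $V$, it is diagonal,
and its entries have imaginary parts
\[
 2\IM x\,\big(p\cdot\mathbf e+k\cdot\mathbf e+\RE x-v/2\big),
 \qquad p\in\Gamma^*.
\]
Since $p\cdot\mathbf e\in2\pi|\gamma_0|^{-1}\Z$, there is $x_*=O(1)$ with
$\|K(x_*)^{-1}\|\le1$.

On the disc $|x|\le8(|x_*|+1)$, the compression of $K(x)$ to the modes
$|p|>C\Lambda$ has an inverse of norm at most $1$. The Schur complement $F(x)$
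onto the remaining $J=O(\Lambda^d)$ modes is holomorphic, and
$\|F(x_*)^{-1}\|\le1$. Thus $|\det F(x_*)|\ge1$, while
$|\det F|\le B:=(C\Lambda^2)^J$ on the disc. Also
$\|K^{-1}\|\le C(1+\|F^{-1}\|)$, so $|\det F|\le C\delta B$ on $I$.

Interpolate $\det F$ at $n+1$ equally spaced points of $\overline I$, and
evaluate at $x_*$. Lagrange's formula, with Hermite's remainder, gives
\[
 1\le C\delta B\,(C/|I|)^n+2^{-n}B.
\]
The choice $n=\lceil\log_2(2B)\rceil\le\Lambda^{d+1}$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
Let $t$ and $\lambda$ be large, with $\lambda\le\ln t$, and put
$\varrho=\lambda^{-2d-4}$. Cut a fundamental parallelepiped of $\Gamma^*$ into
$O(\varrho^{-d})$ convex pieces of diameter at most $\varrho/8$. In each
piece, pick a point $k_0$, and a number $E_0\in[\lambda^2,2\lambda^2]$ at
distance at least $\lambda^{-d}$ from $\spec H(k_0)$.

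By the resolvent series, the Riesz projection $\Pi(k)$ of $H(k)$ for the
circle $|z|=E_0$ is holomorphic in the complex ball $|k-k_0|\le\varrho$. It
stays within $1/2$ of $\Pi_0=\Pi(k_0)$. On the range of $\Pi_0$, which has
dimension $J=O(\lambda^d)$, define
\[
 S(k)=\Pi(k)\big(\Pi_0\Pi(k)\Pi_0\big)^{-1/2},\qquad
 h(k)=S(\overline k)^*H(k)S(k).
\]
The matrix $h$ is holomorphic and $\|h\|\le C\lambda^{d+4}$. For real $k$,
$S(k)$ is an isometry onto the range of $\Pi(k)$. The $\Pi(k)$, over all the
pieces, define an orthogonal projection $\Pi$ of $L^2(\R^d)$ which commutes
with $H$, and
\begin{equation}\label{eq:high}
 \|(1-\Pi)f\|_{L^2}\le\lambda^{-2n}\|H^nf\|_{L^2},\qquad n\in\N.
\end{equation}

Let $f_1,f_2$ be unit vectors of $L^2$, supported in $Y+\gamma_1$ and
$Y+\gamma_2$. Then $\langle f_1,\Pi e^{-itH}f_2\rangle$ is the mean over $k$
of
\[
 e^{ik\cdot(\gamma_1-\gamma_2)}\tr\big(B(k)e^{-ith(k)}\big),
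\]
where $B(k)$ has rank at most one, and is holomorphic and uniformly bounded in
each ball. We integrate first along a segment $k=k'+x\mathbf e$ contained in
one piece. Replace $h$ and $B$ by their Taylor polynomials in $x$ of degree
$D=\lceil10\ln t\rceil$. This changes them by $O(t^{-3})$, and the integrand
by $O(t^{-1})$.

By Rellich's theorem \cite[Chapter II]{Kato}, we can now write
$h(x)=\sum_j z_j(x)P_j(x)$, with distinct analytic eigenvalues and analytic
orthogonal projections. With $v=\mathbf e\cdot(\gamma_1-\gamma_2)/t$, we have
to estimate
\[
 \int a_j(x)e^{-it(z_j(x)-vx)}dx,\qquad a_j=\tr(BP_j)=O(1).
\]
The function $p(x,z)=\prod_j(z-z_j(x))$ is the square-free part of the
characteristic polynomial of $h$, so it is a polynomial of degree at most
$JD$. Let $q(x,z,w)=(p(x,w)-p(x,z))/(w-z)$. At $z=z_j(x)$,
\[
 z_j'=-\frac{\partial_xp}{\partial_zp},\qquad
 P_j=\frac{q(x,z,h(x))}{\partial_zp}.
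\]
Hence $z_j'$, $\RE a_j$ and $\IM a_j$ are rational functions of $(x,z_j(x))$
of degree $O(JD)$. By B\'ezout's theorem, each of them is constant or takes
every value $O(J^2D^2)$ times. In particular, $a_j$ has total variation at
most $(\ln t)^C$. Likewise, the set $\{|z_j'-v|\le t^{-1/2}\}$ and its
complement consist of at most $(\ln t)^C$ intervals.

On the complement, the total variation of $(z_j'-v)^{-1}$ is at most
$t^{1/2}(\ln t)^C$, and an integration by parts bounds the integral by
$t^{-1/2}(\ln t)^C$. If the set itself is not empty, then
$|v|\le\sup\|h'\|+1\le C\lambda^{3d+8}$. Lemma~\ref{lem:thomas} applies to
each of its intervals, with $\Lambda=\lambda^{2d+5}$ and $\delta=2t^{-1/2}$.
Summing over the intervals, the branches and the pieces, we find $m=m(d)$ such
that
\[
 |\langle f_1,\Pi e^{-itH}f_2\rangle|\le(\ln t)^C\exp(-\lambda^{-m}\ln t),
\]
uniformly in $f_1,f_2,\gamma_1,\gamma_2$.

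Take $\lambda=(\ln t)^{1/(m+1)}$. Since
$\sum_\gamma\|f\|_{L^2(Y+\gamma)}<\infty$, this bound and \eqref{eq:high} show
that $\sup_\gamma\|\psi(t)\|_{L^2(Y+\gamma)}$ decays faster than every
negative power of $\ln t$. As $V$ is smooth, all Sobolev norms of $\psi(t)$
remain bounded. The Gagliardo--Nirenberg inequality on each cell completes the
proof.
\end{proof}

\end{document}
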